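\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\tu}{\tilde u}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\was}{w_{\mathrm{as}}}
\newcommand{\NPC}{N^{\mathrm{PC}}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[Soliton-Free Solutions Without Integrability]{Long-Time Behavior of Soliton-Free Solutions to Non-Integrable Focusing and Derivative Nonlinear Schr\"odinger Equations}
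\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Zakharov--Manakov asymptotic formula holds for large solutions of equations that are not integrable. For the one-dimensional Schr\"odinger equation with any gauge-invariant nonlinearity that is focusing and cubic at small amplitude, every localized solution that tends to zero uniformly has an asymptotic profile with a logarithmic phase correction. The same holds for the derivative nonlinear Schr\"odinger equation with a quintic or higher-order term of any size, if the solution decays at a power rate faster than $t^{-1/4}$. There is no smallness assumption and no spectral assumption. The proof combines a virial inequality with the approximate conservation of scattering data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the behavior as $t\to+\infty$ of large solutions of
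\begin{equation}\label{eq}
iu_t+u_{xx}+f(|u|^2)u=i\eps(|u|^2u)_x,\qquad x\in\R .
\end{equation}
Here $\eps\in\R$, and $f\in C^2([0,\infty))$ is real with $f(0)=0$. We set $\beta=f'(0)$ and assume $(\beta,\eps)\ne(0,0)$. A \emph{solution} will always be a nonzero solution in $C([0,\infty);H^{2,2})$, where $H^{2,2}=\{u\in H^2(\R):x^2u\in L^2\}$.

If $f$ is linear, \eqref{eq} is integrable \cite{KN,WKI}. This case contains the cubic nonlinear Schr\"odinger equation (NLS, $\eps=0$) and the derivative equation (DNLS, $f=0$). Zakharov and Manakov \cite{ZM} found the asymptotic form of NLS solutions without solitons, and the steepest descent method of Deift and Zhou \cite{DZ93,DZ03} made such formulas rigorous. For DNLS, Liu, Perry and Sulem \cite{LPS}, following Kitaev and Vartanian \cite{KV}, proved the formula for $H^{2,2}$ data with no eigenvalues and no spectral singularities. Finitely many solitons were included in \cite{JLPS} for DNLS and in \cite{BJM} for focusing NLS. Spectral singularities occur even for Schwartz data \cite{Zhou}, and the effect of a single one was studied in \cite{Kam}. Global existence for DNLS is now known for all data in $L^2$ \cite{JLPS2,BP,HKNV}.

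Much less is known if $f$ is not linear, as for the cubic-quintic and saturable nonlinearities, or for DNLS with a quintic term. PDE methods give modified scattering for small data \cite{HN,HNU,IT}. For large data, Deift and Zhou \cite{DZ02} treated the \emph{defocusing} NLS with a higher-order term whose coefficient is small in terms of the data. Large solutions with prescribed behavior at $t=\infty$ have been constructed for defocusing long-range equations \cite{KM}. Tao \cite{Tao} described the radiation of general bounded solutions of focusing equations in high dimensions, where the nonlinearity is short-range.

We ask whether the absence of solitons is by itself enough to force the Zakharov--Manakov formula. Without a conserved spectrum, ``soliton-free'' needs a dynamical meaning, and we take it to be
\begin{equation}\label{free}
\|u(t)\|_\infty\to0\qquad\text{as }t\to\infty .
\end{equation}
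For a solution bounded in $H^1$, this says exactly that no sequence of translates $u(\cdot+x_n,t_n)$ with $t_n\to\infty$ has a nonzero weak limit.

To state the results, write
\begin{equation}\label{w}
\xi=\frac{x}{2t},\qquad u(x,t)=\frac{e^{ix^2/4t}}{\sqrt{2t}}\,w(\xi,t),\qquad
d\mu_t=|w(\xi,t)|^2d\xi,\qquad \gamma(\xi)=\frac{\beta+\eps\xi}{2}.
\end{equation}
Each measure $\mu_t$ has total mass $M=\|u(0)\|_2^2$.

\begin{definition}
A solution has \emph{Zakharov--Manakov asymptotics} if there are $\alpha\in L^2(\R)$ and a singular measure $\mu_s\ge0$ such that, as $t\to\infty$,
\begin{enumerate}
\item[(i)] $\mu_t$ converges weakly to $\mu=|\alpha|^2d\xi+\mu_s$;
\item[(ii)] with $\nu=\gamma|\alpha|^2$,
\begin{equation}\label{ZM}
u(x,t)=\frac{e^{ix^2/4t}}{\sqrt{2t}}\Big(\alpha(\xi)e^{i\nu(\xi)\log 2t}+\mathcal R(\xi,t)\Big),
\end{equation}
where $\mathcal R(\cdot,t)\to0$ in $L^p(\R)$ for $1\le p<2$, and in $L^2(C)$ for every closed set $C$ with $\mu_s(C)=0$.
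\end{enumerate}
\end{definition}

\begin{theorem}\label{thm1}
Let $\eps=0$ and $f'(0)>0$. Every solution of \eqref{eq} that satisfies \eqref{free} has Zakharov--Manakov asymptotics. Moreover,
\begin{equation}\label{L4}
\frac1T\int_T^{2T}\|u(t)\|_4^4\,dt\lesssim T^{-2/3}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\eps$ and $f$ be arbitrary, with $(\beta,\eps)\neq(0,0)$. Every solution of \eqref{eq} with $\|u(t)\|_\infty\lesssim t^{-q}$ for some $q>1/4$ has Zakharov--Manakov asymptotics.
\end{theorem}

The profile $\alpha$ is given by connection formulas of the integrable type. For real $z$ with $\gamma(z)\ne0$, put
\[
\vs=\operatorname{sgn}\gamma(z),\qquad k=\sqrt{\vs\gamma(z)},\qquad U[g]=\mat0g{-\vs\bar g}0,\qquad\sigma_3=\mat100{-1}.
\]
The spectral problem attached to the cubic part of \eqref{eq} is
\begin{equation}\label{Lax}
\Psi_x=\Big(\frac{iz}{2}\sigma_3+kU[u]\Big)\Psi .
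\end{equation}
Let $\Psi^\pm$ be the solutions asymptotic to $e^{i\theta\sigma_3/2}$ as $x\to\pm\infty$, where $\theta=zx-z^2t$. Then
\[
\Psi^-=\Psi^+S,\qquad S=S(t,z)=\mat{\bar a}{b}{-\vs\bar b}{a},\qquad |a|^2+\vs|b|^2=1 .
\]
The matrix $S$ is independent of $t$ when $f$ is linear.

\begin{theorem}\label{thm3}
In the setting of either theorem, $a(t,\cdot)$ and $b(t,\cdot)$ converge locally in measure to functions $a_\infty$ and $b_\infty$ as $t\to\infty$ in a set of density one. For almost every $\xi$,
\begin{equation}\label{nu}
\nu(\xi)=-\frac1\pi\log|a_\infty(\xi)|,
\end{equation}
and, where $\alpha(\xi)\ne0$,
\begin{multline}\label{arg}
\arg\alpha(\xi)=\arg b_\infty(\xi)-\frac\pi4-\arg\Gamma(1+i\nu(\xi))\\
+\lim_{y\downarrow0}\Big(\gamma(\xi)\int\frac{|s-\xi|\,d\mu(s)}{(s-\xi)^2+y^2}+2\nu(\xi)\log y\Big).
\end{multline}
\end{theorem}

\begin{remark}
Theorem \ref{thm1} is a dichotomy for all global solutions: either $\limsup\|u(t)\|_\infty>0$, or \eqref{ZM} holds. No rate is assumed in \eqref{free}, and the rate \eqref{L4} is part of the conclusion.
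\end{remark}

\begin{remark}
Formula \eqref{ZM} holds in $L^2$ outside an open set of rays of arbitrarily small measure. It holds in $L^2(\R)$ exactly when $\mu_s=0$, which is the case if $\liminf t\|u(t)\|_4^4<\infty$. The remainder estimate is weaker than the uniform one of \cite{LPS}. A uniform one cannot hold here, because spectral singularities are allowed, and by \eqref{nu} they make $\alpha$ unbounded.
\end{remark}

\begin{remark}
For $\eps\ne0$ we have not been able to replace the rate in Theorem \ref{thm2} by \eqref{free}. Our virial inequality uses the equality of mass flux and momentum density, which fails in that case. The threshold $t^{-1/4}$ is the rate left invariant by the scaling of DNLS with a quintic term.
\end{remark}

Section \ref{s:sum} outlines the argument. Section \ref{s:decay} proves the decay estimates. Sections \ref{s:spec} and \ref{s:conv} study the scattering data and their limit. Section \ref{s:model} compares the Jost solutions with a model problem, and Section \ref{s:asy} completes the proofs. The model is solved in Appendix \ref{app}.

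\section{Summary of the Proof}\label{s:sum}

Throughout, $t$ and $T$ are large, and implied constants may depend on the solution. We write
\[
\rho=|u|^2,\qquad \tu=e^{-ix^2/4t}u,\qquad K(t)=\|\tu_x\|_2^2,\qquad P(t)=\|u\|_4^4 .
\]
The letter $J$ denotes a compact interval on which $\gamma\ne0$, and $|\cdot|$ is the Hilbert--Schmidt norm on matrices.

\medskip\noindent\textbf{Step 1.} We prove that $K$ and $P$ decay like a power of $t$, at least on average. Under \eqref{free} alone, this rests on the fact that the pseudo-conformal energy is almost nonincreasing. The virial weight that shows this is built from the solution, by projecting onto the cone of monotone functions. It plays the role of Graf's vector field in $N$-body scattering \cite{Graf}. The projection is familiar from sticky particle dynamics \cite{NS}, and a slope-constrained projection also appears in recent work on blow-up \cite{BU}.

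\medskip\noindent\textbf{Step 2.} We show that the scattering data converge. Since $S$ may be large when $\vs=-1$, we use the bounded matrix $\bs=S/|S|^2$. This inversion satisfies
\begin{equation}\label{inv}
|\bs-\bs'|=\frac{|S-S'|}{|S||S'|}.
\end{equation}
Call a set $\cT$ of times \emph{admissible} if it has density one and, for each $J$, there are $\kappa>0$ and $\bs_\infty$ with
\begin{equation}\label{adm}
\|\bs(t,\cdot)-\bs_\infty\|_{L^1(J)}\lesssim t^{-\kappa},\qquad t\in\cT .
\end{equation}
We construct such a set. The power rate gives $\bs_\infty$ a little regularity at almost every point.

\medskip\noindent\textbf{Step 3.} At such a point we compare the Jost solutions with the parabolic cylinder model of \cite{Its,DZ93}. A Liouville-type estimate takes the place of a contour deformation. It identifies local averages of $w$.

\medskip\noindent\textbf{Step 4.} These averages account for all of the absolutely continuous part of $\mu$, and this gives strong convergence. A short-time estimate covers the times outside $\cT$.

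\section{Decay Estimates}\label{s:decay}

From now on $u$ satisfies \eqref{free}.

\subsection{The pseudo-conformal identity}
Let $G(\rho)=\int_0^\rho f$ and $\Pi=\rho f-G$. The function $v=u\exp(-\frac{i\eps}2\int_{-\infty}^x\rho)$ solves $iv_t+v_{xx}+f(\rho)v=i\eps\rho v_x$. With $p=\Imag(\bar vv_x)$,
\[
\rho_t+(2p-\tfrac\eps2\rho^2)_x=0,\qquad p_t+(2|v_x|^2-\eps\rho p-\tfrac12\rho_{xx}-\Pi)_x=0,
\]
and the energy $\int(|v_x|^2-\frac\eps2\rho p-G)$ is conserved. Since $u$ is bounded, it follows that
\begin{equation}\label{moment}
\|u(t)\|_{H^1}\lesssim1,\qquad\|xu(t)\|_2\lesssim t .
\end{equation}
The same laws show that $\cE(t)=\int\big(|v_x-\frac{ix}{2t}v|^2-\frac\eps2\rho p-G\big)dx$ satisfies
\begin{equation}\label{pc}
(t^2\cE)'=t\int(\rho f-3G)\,dx-\frac\eps4\int x\rho^2\,dx .
\end{equation}
The right side is $O(t\|u\|_\infty^2)$, and $K\lesssim|\cE|+\|u\|_\infty^2$. Hence $\cE\to0$ and $K\to0$. In Theorem \ref{thm2} we may assume $q\le1/2$, and then
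\begin{equation}\label{Kq}
K(t)\lesssim t^{-2q}.
\end{equation}
The distribution function $M_t(\xi)=\mu_t((-\infty,\xi])$ has time derivative $-2\Imag(\bar\tu\tu_x)+\frac{3\eps}2\rho^2$. Since $P\lesssim K^{1/2}$,
\begin{equation}\label{flux}
\|\partial_tM_t\|_{L^1(d\xi)}\lesssim t^{-1}K(t)^{1/2}.
\end{equation}

\subsection{A virial inequality}

\begin{lemma}\label{l:vir}
Let $\eps=0$ and $d>0$. Let $\chi\ge0$ be smooth and supported in $[T,4T]$, with $\chi+T|\chi'|\lesssim1$. Then
\[
\int\chi\,\cE'\,dt\le C\Big(\frac dT+\frac1{dT}\int_T^{4T}K^{1/2}dt\Big).
\]
\end{lemma}

\begin{proof}
We use the time $s=-1/4t$. Put $\varrho=|w|^2$ and $j=2\Imag(\bar ww_\xi)$. From $iw_s+w_{\xi\xi}+4t^2f(\varrho/2t)w=0$ we get
\[
\varrho_s+j_\xi=0,\qquad j_s+\Sigma_\xi=0,\qquad\Sigma=4|w_\xi|^2-\varrho_{\xi\xi}-16t^3\Pi(\varrho/2t).
\]
The last term of $\Sigma$ is $O(T\varrho^2)$. By \eqref{pc},
\begin{equation}\label{Sig}
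\int\Sigma\,d\xi=8t^2\Big(2K-\int\Pi(\rho)\,dx\Big)=-8t^3\cE'.
\end{equation}
Let $\ell=(Td)^{-1/2}$. A subscript $\ell$ denotes convolution with $(\pi\ell)^{-1}\operatorname{sech}(\xi/\ell)$.

\emph{The weight.} Define $X(s,y)$ for $0<y<M$ by $\int_{-\infty}^X\varrho_\ell\,d\xi=y$. Then $X(s,\cdot)\in L^2(0,M)$, and
\[
V:=X_s=\frac{j_\ell}{\varrho_\ell},\qquad V_s=-\frac{\mathsf p_\xi}{\varrho_\ell},\qquad\text{where }\mathsf p=\Sigma_\ell-\frac{j_\ell^2}{\varrho_\ell}.
\]
Derivatives of the kernel are bounded by multiples of the kernel, so $\mathsf p\in W^{1,1}(\R)$. Also $\|V\|_{L^2(dy)}\le2\|w_\xi\|_2=4tK^{1/2}$.

Let $\mathsf P$ be the projection of $L^2(0,M)$ onto the convex cone of nondecreasing functions. It preserves order, and $I-\mathsf P$ is $1$-Lipschitz. Moreover $\mathsf Pg$ is the derivative of the greatest convex minorant of the primitive of $g$; see \cite{NS}. Set
\[
Y=\mathsf P(X-y/d),\qquad Z=X-Y .
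\]
Since $X-M/d\le X-y/d\le X$ and $X$ is increasing, $0\le Z\le M/d$. Also $\|Z_s\|_2\le\|V\|_2$ for almost every $s$.

Let $\mathcal C$ be the contact set, where the primitive of $X-y/d$ equals its convex minorant. On $\mathcal C$ we have $Y=X-y/d$, and off $\mathcal C$ the function $Y$ is locally constant. Thus, as a function of $\xi=X$, the weight satisfies $0\le Z_\xi\le1$, with $Z_\xi=1$ off $\mathcal C$.

The function $\mathcal I(s)=\int_0^MZV\,dy$ is Lipschitz, and $|\mathcal I|\lesssim TK^{1/2}/d$. Almost everywhere,
\begin{equation}\label{I}
\mathcal I'\le\int V^2dy+\int Z_\xi\,\mathsf p\,d\xi
\le\int\Sigma\,d\xi+\int_{\mathcal C}\max(-\mathsf p,0)\,d\xi .
\end{equation}

\emph{The pressure on the contact set.} Let $y_0\in\mathcal C$ and $\xi_0=X(y_0)$. The primitive lies above its tangent at $y_0$, that is,
\[
\int_{y_0}^y\big(X(y')-X(y_0)\big)dy'\ge\frac{(y-y_0)^2}{2d}\qquad\text{for all }y .
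\]
Since $X$ is increasing, $|X(y)-X(y_0)|\ge|y-y_0|/2d$. Hence $\varrho_\ell$ has mass at most $4dL$ in $[\xi_0-L,\xi_0+L]$, for every $L$. On $I_n=\xi_0+[n\ell,(n+1)\ell]$ this gives
\[
m_n:=\int_{I_n}\varrho\lesssim d\ell\langle n\rangle .
\]
Put $e_n=\int_{I_n}(\partial_\xi|w|)^2$. Then $\int_{I_n}\varrho^2\le m_n^2/\ell+2m_n^{3/2}e_n^{1/2}$. We also have
\[
4|w_\xi|^2=j^2/\varrho+4(\partial_\xi|w|)^2,\qquad (j^2/\varrho)_\ell\ge j_\ell^2/\varrho_\ell,\qquad|\varrho_\ell''|\le\ell^{-2}\varrho_\ell .
\]
Combining these facts and using $\ell^{-2}=Td$,
\begin{align*}
\mathsf p(\xi_0)&\ge\sum_n\frac{e^{-|n|}}\ell\Big(ce_n-CTm_n^{3/2}e_n^{1/2}-CT\frac{m_n^2}{\ell}-C\frac{m_n}{\ell^2}\Big)\\
&\ge-C\sum_n\frac{e^{-|n|}}\ell\,m_n\Big(T^2m_n^2+\frac{Tm_n}\ell+Td\Big)
\ge-CTd\int e^{-|\xi-\xi_0|/2\ell}\varrho(\xi)\frac{d\xi}\ell .
\end{align*}
So the last term of \eqref{I} is at most $CTd$, and \eqref{Sig} gives $8t^3\cE'\le CTd-d\mathcal I/ds$. Multiply by $\chi/2t$, integrate against $ds=dt/4t^2$, and integrate the last term by parts.
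\end{proof}

\begin{proposition}\label{p:decay}
If $\eps=0$ and $\beta>0$, then
\begin{equation}\label{avg}
\int_T^{4T}(K+P)\,dt\lesssim T^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{pc} and \eqref{free}, $(t^2\cE)'=-(\beta/2+o(1))\,tP$. So for a suitable $C_0$, the function $e(t)=C_0t^{-2}-\cE(t)$ satisfies $t^2e\ge1$, and $t^2e$ is increasing for large $t$. Since $K=\cE+\int G\le C_0t^{-2}+CP$, integration gives
\begin{equation}\label{KPe}
\frac1T\int_T^{4T}(K+P)\,dt\lesssim e(4T).
\end{equation}
Let $\chi$ increase smoothly from $0$ to $1$ on $[T,2T]$, with $|\chi'|\lesssim1/T$. Since $\cE\to0$,
\[
\int\chi\cE'dt=-\int\chi'\cE\,dt\ge\tfrac14e(T)-C_0T^{-2}.
\]
Write $\chi(t)=\sum_{n\ge0}\big(\chi(2^{-n}t)-\chi(2^{-n-1}t)\big)$. Apply Lemma \ref{l:vir} to the $n$th term with $T_n=2^nT$ and $d=T_n^{1/3}$. By \eqref{KPe},
\[
e(T)\le C\sum_{n\ge0}\Big(T_n^{-2/3}+T_n^{-1/3}e(4T_n)^{1/2}\Big).
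\]
Thus a bound $e\le Bt^{-\lambda}$ with $0\le\lambda\le2/3$ implies $e\le C'(1+\sqrt B)\,t^{-1/3-\lambda/2}$ on the same half-line, with $C'$ independent of $B$ and $\lambda$. Iterate from $\lambda=0$. The constants stay bounded and the exponents tend to $2/3$. Hence $e\lesssim t^{-2/3}$, and \eqref{KPe} finishes the proof.
\end{proof}

This proves \eqref{L4}. By \eqref{flux} together with \eqref{Kq} or \eqref{avg}, and by \eqref{moment}, in both theorems $\mu_t$ converges weakly to a measure $\mu$ of mass $M$.

\section{The Spectral Problem}\label{s:spec}

Fix $J$. Let $\Omega$ be the part of a small closed complex neighborhood of $J$ that lies in $\Imag z\ge0$. The function $k$ extends analytically to $\Omega$, with $|\Imag k|\lesssim\Imag z$. Let $\phi$ be the first column of $e^{-i\theta/2}\Psi^+$, let $\psi$ be the second column of $e^{i\theta/2}\Psi^-$, and let $m=(\phi,\psi)$. Since $u(t)\in L^1$, the matrix $m$ is continuous on $\Omega$ and analytic inside, and $\det m=a$. We have
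\begin{equation}\label{psi}
\psi_1'=iz\psi_1+ku\psi_2,\qquad\psi_2'=-\vs k\bar u\psi_1,\qquad\psi(-\infty)=(0,1)^T.
\end{equation}
The column $\phi$ satisfies a system of the same form after reversing $x$ and exchanging components. Put $r_-=\psi_1/\psi_2$ and $r_+=\phi_2/\phi_1$, so that
\begin{equation}\label{ric}
r_-'=izr_-+k(u+\vs\bar ur_-^2).
\end{equation}

\subsection{Bounds on the Jost solutions}
For $\vs=-1$, the next lemma is a local form of a standard estimate for the nonlinear Fourier transform \cite{TT}.

\begin{lemma}\label{l:h}
On $\Omega$ we have $|a|^\vs\lesssim1$. If $\vs=1$, then $|m|\lesssim1$; in this case set $h=1$. If $\vs=-1$, then $|r_\pm|<1$ and
\[
|m/a|^2\lesssim h:=\Real\frac{1+r_+r_-}{1-r_+r_-}.
\]
In both cases $h$ is a positive harmonic function of $z$, and for some $c_0>0$,
\begin{equation}\label{h2}
h\le2\qquad\text{whenever}\qquad\int e^{-|x-x'|\Imag z}|u(x')|\,dx'\le c_0 .
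\end{equation}
The constants are independent of $x$ and of large $t$.
\end{lemma}

\begin{proof}
Let $Q=|\psi_2|^2+\vs|\psi_1|^2$. By \eqref{psi},
\[
Q'=-2\vs\Imag z\,|\psi_1|^2-4\vs\Imag k\,\Imag(u\psi_2\bar\psi_1),
\]
and the last term is at most $\Imag z\,(|\psi_1|^2+C\rho|\psi_2|^2)$ in modulus. If $\vs=1$, then $Q'\le C\rho Q$, so $Q\le e^{CM}$. If $\vs=-1$, then $Q'\ge-C\rho\Imag z\,Q$ as soon as $C\rho\le1$, so $Q\ge c>0$. The same holds for $\phi$.

For $\vs=-1$ we obtain $|r_\pm|<1$ and $|a|\ge|\phi_1\psi_2|-|\phi_2\psi_1|\ge c$. Since $a=\phi_1\psi_2(1-r_+r_-)$,
\[
|\phi/a|^2\le\frac2{|\psi_2|^2|1-r_+r_-|^2}\lesssim\frac{1-|r_-|^2}{|1-r_+r_-|^2}\le h,
\]
and likewise for $\psi$. Finally, \eqref{ric} bounds $|r_\pm|$ by $2|k|$ times the integral in \eqref{h2}.
\end{proof}

For real $z$ the lemma gives, in both cases,
\begin{equation}\label{Psih}
|\Psi^\pm|^2\lesssim h|S|^2 .
\end{equation}
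The Poisson formula in a half-disc and \eqref{h2} give
\begin{equation}\label{hint}
\int_{z_0-y}^{z_0+y}h\,dz\lesssim y\,h(z_0+iy)\lesssim y\qquad\text{for }z_0\in J,\quad \|u\|_\infty\ll y\ll1 .
\end{equation}

\begin{lemma}\label{l:delta}
Fix $z\in\Omega$ with $\Imag z>0$, and $\xi$ with $\mu(\{\xi\})=0$. As $t\to\infty$, the matrix $m$ at $x=2t\xi$ tends to $\diag(\delta_+,\delta_-)$, where
\[
\delta_\pm(z)=\exp\Big(i\gamma(z)\int_{\pm(s-\xi)>0}\frac{d\mu(s)}{s-z}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{ric} and a continuity argument, $|r_-|\lesssim\|u\|_\infty$. The function $e=r_--iku/(z-x/2t)$ satisfies
\[
e'-ize=O\big(|\tu_x|+|u|/t+|u|\|u\|_\infty^2\big),
\]
so $\|e\|_2\to0$. Insert this in $\psi_2=\exp(-\vs k\int_{-\infty}^x\bar ur_-)$ and use $\mu_t\to\mu$. The column $\phi$ is treated in the same way.
\end{proof}

\subsection{Regularity of the limiting data}

\begin{lemma}\label{l:reg}
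Suppose $\cT$ is admissible. After decreasing $\kappa$ (so that $\kappa<1/4$), we have for small $y$
\begin{equation}\label{besov}
\|\bs_\infty(\cdot+y)-\bs_\infty\|_{L^1(J)}\lesssim|y|^{3\kappa}.
\end{equation}
For almost every $\xi\in J$, the entry $(\bs_\infty)_{22}(\xi)$ is nonzero, and for small $y>0$
\begin{equation}\label{holder}
\int_{|z-\xi|<y}|\bs_\infty(z)-\bs_\infty(\xi)|\,dz\le C_\xi\,y^{1+2\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $e^{-i\theta\sigma_3/2}\Psi$ solves a system with coefficient $kU[ue^{-i\theta}]$. Variation of constants gives
\[
|S(t,z+y)-S(t,z)|\lesssim|y|^{1/4}\int(|x|+t)^{1/4}|u|\,|\Psi^+(z+y)||\Psi^-(z)|\,dx .
\]
By \eqref{inv}, \eqref{Psih}, \eqref{hint} and \eqref{moment}, $\|\bs(t,\cdot+y)-\bs(t,\cdot)\|_{L^1(J)}\lesssim|y|^{1/4}t^{3/4}$. Take $t\in\cT$ comparable to $|y|^{-1/4}$ and use \eqref{adm} on a slightly larger interval. This gives \eqref{besov}. By Fubini's theorem, $|y|^{-1-2\kappa}|\bs_\infty(\xi+y)-\bs_\infty(\xi)|$ is integrable near $y=0$ for almost every $\xi$, and \eqref{holder} follows.

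The function $\log|a|^\vs$ is subharmonic and bounded above on $\Omega$. By Lemma \ref{l:delta} it is bounded below at a fixed interior point. Hence $\int_J\log|a|^\vs dz\ge-C$. Since $|\bs_{22}|$ is comparable to $|a|^\vs$, Fatou's lemma shows that $(\bs_\infty)_{22}\ne0$ almost everywhere.
\end{proof}

Consequently $S(t,\cdot)$ converges in measure along $\cT$ to $S_\infty=\bs_\infty/|\bs_\infty|^2$. This defines $a_\infty$ and $b_\infty$, and $a_\infty\ne0$ almost everywhere.

\section{Convergence of the Scattering Data}\label{s:conv}

For real $z$, let $A$ be the coefficient matrix in \eqref{Lax}, and put
\[
B=i\big(\gamma(z)\rho-\tfrac12z^2\big)\sigma_3+kU[iu_x-zu+\eps\rho u],\qquad F=i\big(f(\rho)-\beta\rho\big)u .
\]
A direct computation from \eqref{eq} gives
\begin{equation}\label{curv}
A_t-B_x+AB-BA=kU[F].
\end{equation}
Note that $|F|\lesssim|u|^5$. Since $B\to-\frac i2z^2\sigma_3$ as $|x|\to\infty$, it follows that
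\begin{equation}\label{St}
\partial_tS=\int(\Psi^+)^{-1}kU[F]\Psi^-dx .
\end{equation}
We shall use the gauge $\tilde\Psi=e^{-ix^2\sigma_3/8t}\Psi$, in which \eqref{Lax} reads
\begin{equation}\label{Laxt}
\tilde\Psi_x=\big(\tfrac i2(z-\xi)\sigma_3+kU[\tu]\big)\tilde\Psi .
\end{equation}

\subsection{Solutions with a decay rate}

\begin{proposition}\label{p:adm2}
Under the hypothesis of Theorem \ref{thm2}, the set of all large times is admissible.
\end{proposition}

\begin{proof}
Let $y=t^{-1/4}$, $\tilde F=e^{-ix^2/4t}F$ and $W=ik\sigma_3U[\tilde F]/(z-\xi+iy)$. By \eqref{Laxt},
\[
\big((\tilde\Psi^+)^{-1}W\tilde\Psi^-\big)_x=(\tilde\Psi^+)^{-1}\Big(\frac{z-\xi}{z-\xi+iy}kU[\tilde F]+W_x+O(|u||W|)\Big)\tilde\Psi^- .
\]
The left side has integral zero. Subtracting from \eqref{St}, and using \eqref{inv} and \eqref{Psih},
\[
|\partial_t\bs|\lesssim\int\frac{h}{|z-\xi|+y}\big(|u|^4|\tu_x|+y|u|^5\big)dx .
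\]
Cover $J$ by intervals of length $y$ and apply \eqref{hint}. The first factor then has integral $O(\log t)$ over $z\in J$, uniformly in $x$. By \eqref{Kq}, $\|\partial_t\bs\|_{L^1(J)}\lesssim t^{-1/4-3q}\log t$, and $1/4+3q>1$.
\end{proof}

\subsection{Solutions without a decay rate}
Now let $\eps=0$ and $\beta>0$. Then $\vs=1$, $\gamma$ and $k$ are constants, and all transfer matrices are unitary. The bound \eqref{avg} holds only on average, so $u$ might concentrate for short times. We therefore use \eqref{curv} only in a narrow sector around the ray $\xi=z$. Set
\[
\cT=\{t:K(t)+P(t)\le t^{-7/15}\},\qquad\epsilon_0=1/300 .
\]
By \eqref{avg},
\begin{equation}\label{gaps}
|[T,4T]\setminus\cT|\lesssim T^{4/5}.
\end{equation}

\begin{lemma}\label{l:loc}
Let $I\subset[T,4T]$ be an interval of length at most $L$. Let $r\gtrsim L^{1/2}T^{-5/6}$ and $2\le p\le6$. For $z$ outside a set of measure $O(T^{-\epsilon_0})$,
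\[
\int_I\int_{|\xi-z|\le2r}|u|^pdx\,dt\lesssim T^{3\epsilon_0}r^{p/2}L\,(T^{1/3}/L)^{(p-2)/4}.
\]
\end{lemma}

\begin{proof}
Let $u_z=\varphi((\xi-z)/r)\tu$, where $\varphi$ is a cutoff equal to $1$ on $[-2,2]$. By \eqref{flux} and \eqref{avg},
\begin{gather*}
\int\sup_{t\in I}\|u_z\|_2^2\,dz\lesssim r+T^{-1}\int_IK^{1/2}dt\lesssim r,\\
\int\!\!\int_I\|\partial_xu_z\|_2^2\,dt\,dz\lesssim rT^{1/3}+\frac L{rT^2}\lesssim rT^{1/3}.
\end{gather*}
Now apply Chebyshev's inequality in $z$, the bound $\|g\|_p^p\lesssim\|g\|_2^{(p+2)/2}\|g'\|_2^{(p-2)/2}$, and H\"older's inequality in $t$.
\end{proof}

Define $p_0$ by $1/p_0=1/2+\epsilon_0$, and fix $p_1\in(p_0,2)$. For a function $g$ on an interval, let $\|g\|_*$ be the $p_1$-variation of its primitive. Clearly $\|g\|_*\le\|g\|_1$. Also
\begin{equation}\label{BV}
\|\varphi g\|_*\lesssim(\sup|\varphi|+\operatorname{Var}\varphi)\|g\|_*,
\end{equation}
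because $\varphi$ is a superposition of indicator functions of intervals. We use two known facts.

First, the transfer matrix $\mathsf T$ of a system $\Psi'=\mathsf A\Psi$ with $\mathsf A\in\mathfrak{su}(2)$ satisfies
\begin{equation}\label{Lyons}
|\mathsf T-I|\lesssim\|\mathsf A\|_* .
\end{equation}
This is Lyons' estimate \cite{Lyons}, \cite[Appendix C]{OSTTW} if $\|\mathsf A\|_*$ is small, and is trivial otherwise. Second, the variational Menshov--Paley--Zygmund theorem \cite[Appendix B]{OSTTW} states that
\begin{equation}\label{MPZ}
\big\|\,\|e^{-izx}g(x)\|_*\big\|_{L^{p_0'}(dz)}\lesssim\|g\|_{p_0}.
\end{equation}

\begin{lemma}\label{l:ad}
Let $\mathsf T$ be the transfer matrix on $[x_1,x_2]$ of the system $\Psi'=(i(\frac\lambda2+d)\sigma_3+U[Q])\Psi$, where $\lambda$ and $d$ are real functions. For an absolutely continuous function $g$, put
\[
e=Q+i\lambda g-g',\qquad\vartheta'=\tfrac\lambda2+d+\lambda|g|^2,\qquad\vartheta(x_1)=0 .
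\]
Then
\begin{multline*}
|\mathsf T-e^{i\vartheta(x_2)\sigma_3}|\lesssim|g(x_1)|+|g(x_2)|\\
+\int|g|\big(|e|+|g'|+|d|+|\lambda||g|^2\big)+\|e^{-2i\vartheta}e\|_* .
\end{multline*}
\end{lemma}

\begin{proof}
Substitute $\Psi=\exp(U[g])\Psi_1$. This change is unitary. Write $Q=-i\lambda g+e+g'$ and expand in $g$ by Taylor's formula. The coefficient matrix for $\Psi_1$ is $i\vartheta'\sigma_3+U[e]$, up to an error bounded by the integrand above. Conjugate by $e^{i\vartheta\sigma_3}$ and apply \eqref{Lyons}.
\end{proof}

\begin{proposition}\label{p:adm1}
Under the hypotheses of Theorem \ref{thm1}, $\cT$ is admissible.
\end{proposition}

\begin{proof}
Let $t_1<t_2$ lie in $\cT\cap[T,4T]$. It suffices to prove
\begin{equation}\label{cauchy}
\|S(t_2,\cdot)-S(t_1,\cdot)\|_{L^1(J)}\lesssim T^{-\epsilon_0}.
\end{equation}
Put $\omega=T^{-7/30}$ and $r=T^{-13/60}$, so that $\omega/r=T^{-5\epsilon_0}$. Let $(z,\zeta)$ be uniformly distributed in $J\times[r,2r]$. Call a quantity \emph{negligible} if it is $O(T^{-\epsilon_0})$ with probability $1-O(T^{-\epsilon_0})$. Any quantity with mean modulus $O(T^{\epsilon_0}\omega/r)$ is negligible. Since $S$ is unitary, we need only show that $S(t_2,z)-S(t_1,z)$ is negligible.

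Cut space-time along the rays $\xi=z\pm\zeta$. Express transfer matrices in terms of
\[
e^{-i\theta\sigma_3/2}\Psi=e^{it(z-\xi)^2\sigma_3/2}\tilde\Psi .
\]
Then $S=S_+S_0S_-$, where the factors correspond to $\xi>z+\zeta$, $|\xi-z|\le\zeta$ and $\xi<z-\zeta$. Let $R_\pm$ be the transfer matrices of $A\,dx+B\,dt$ along the two rays, from $t_1$ to $t_2$.

\emph{The sector.} By \eqref{curv} and unitarity,
\[
|S_0(t_2)-R_+S_0(t_1)R_-^{-1}|\lesssim\int_{t_1}^{t_2}\int_{|\xi-z|\le2r}|u|^5dx\,dt .
\]
This is negligible, because Lemma \ref{l:loc} bounds it by $T^{3\epsilon_0}r^{5/2}T^{1/2}=T^{3\epsilon_0-1/24}$.

\emph{The half-lines.} At $t=t_1$ or $t_2$, apply Lemma \ref{l:ad} to \eqref{Laxt} on $\pm(\xi-z)>\zeta$, with
\[
\lambda=z-\xi,\qquad d=0,\qquad g=\frac{ik\tu}\lambda,\qquad e=-g'=-\frac{ik\tu_x}\lambda-\frac{ik\tu}{2t\lambda^2}.
\]
We have $\|\tu_x\|_2+\|u\|_3^3\lesssim\omega$ and $\|u\|_1\lesssim T^{1/2}$. For fixed $x$, the mean of $\lambda^{-2}1_{|\lambda|\ge r}$ is $O(1/r)$. So the integral in the lemma, and the $L^1$ norm of the second term of $e$, have mean $O(\omega/r)$. The boundary term has mean $O(T^{-1/2}/r)$.

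Up to a constant factor, the remaining part of $e^{-2i\vartheta}e$ is $\varphi\,e^{-izx}g_1$, where
\[
g_1=\frac{e^{ix^2/4t}\tu_x}{\langle\xi\rangle},\qquad\varphi=\frac{\langle\xi\rangle}\lambda\exp\Big(-2i\gamma\int^x\frac\rho\lambda\Big).
\]
The function $g_1$ does not depend on $z$, and $\|g_1\|_{p_0}\lesssim T^{\epsilon_0}\omega$ by H\"older's inequality. The mean of $\sup|\varphi|+\operatorname{Var}\varphi$ is $O(1/r)$. By \eqref{BV}, \eqref{MPZ} and two uses of Chebyshev's inequality, this part contributes $O(T^{3\epsilon_0}\omega/r)$ with probability $1-O(T^{-\epsilon_0})$. Hence, up to negligible errors,
\[
S_\pm(t)=e^{i\vartheta_\pm(t)\sigma_3},\qquad\vartheta_\pm(t)=\gamma\int_{\pm(s-z)>\zeta}\frac{d\mu_t(s)}{z-s}.
\]
By \eqref{flux} and \eqref{avg}, $\|M_{t_2}-M_{t_1}\|_1\lesssim\omega$. An integration by parts then shows that $\vartheta_\pm(t_2)-\vartheta_\pm(t_1)$ has mean modulus $O(\omega/r)$. So $S_\pm(t_2)-S_\pm(t_1)$ is negligible.

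\emph{The rays.} We treat $\xi=z-\zeta$; for the other ray replace $\zeta$ by $-\zeta$. A dot denotes $\partial_t$ at fixed $\xi$. Along the ray,
\[
\dot{\tilde\Psi}=\big(i(\gamma\rho-\tfrac12\zeta^2)\sigma_3+kU[i\tu_x-\zeta\tu]\big)\tilde\Psi .
\]
Let $v=\eta*\tu$, where $\eta$ is a smooth compactly supported probability density in $\xi$ at scale $1/(rT)$. Then
\[
\dot v=iv_{xx}-v/2t+i\eta*(f(\rho)\tu).
\]
Apply Lemma \ref{l:ad} with $\lambda=-\zeta^2$, $d=\gamma\rho$ and $g=ikv/\zeta$. We get
\[
\dot\vartheta=-\tfrac12\zeta^2+\gamma(\rho-|v|^2),\qquad e=k\Big(ig_1-\frac\zeta rg_2+\frac r\zeta g_3\Big)+O(g_4),
\]
where now
\[
g_1=\tu_x,\qquad g_2=r(\tu-v),\qquad g_3=\frac{v_{xx}}r,\qquad g_4=\frac{|v|/t+\eta*|u|^3}r .
\]
These functions of $(\xi,t)$ do not depend on $\zeta$. In norms over $\R\times[t_1,t_2]$ with measure $d\xi\,dt$, estimate \eqref{avg} gives
\[
\|g_1\|_2+\|g_2\|_2+\|g_3\|_2\lesssim\omega,\qquad\|u\|_2\lesssim1,\qquad\|u\|_3^3\lesssim\omega,\qquad\|u\|_4^4\lesssim\omega^2 .
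\]
The last three bounds also hold for $v$. We may average in $(\xi,\zeta)$ in place of $(z,\zeta)$. By H\"older's inequality, each of the following has mean $O(\omega/r)$: the boundary terms and the integral in the lemma, $\int g_4\,dt$, and $\int|\rho-|v|^2|\,dt$.

By \eqref{BV}, it remains to estimate $\|e^{i\zeta^2t}g_j\|_*$ for $j\le3$. Use \eqref{MPZ} in the variable $\zeta^2\in[r^2,4r^2]$. The mean over $\zeta$ is at most
\[
Cr^{-1}\|g_j(\xi,\cdot)\|_{L^{p_0}(dt)}\lesssim r^{-1}T^{\epsilon_0}\|g_j(\xi,\cdot)\|_{L^2(dt)},
\]
so the full mean is $O(T^{\epsilon_0}\omega/r)$. The phase $-\zeta^2t/2$ is removed by the change from $\tilde\Psi$ to $e^{-i\theta\sigma_3/2}\Psi$. Thus $R_\pm-I$ is negligible.

The three estimates together prove \eqref{cauchy}.
\end{proof}

\section{The Model Problem}\label{s:model}

Let $\mathbb H$ be the real algebra of matrices $\left(\begin{smallmatrix}p&g\\-\vs\bar g&\bar p\end{smallmatrix}\right)$. It contains $\Psi^\pm$ for real $z$. Every complex $2\times2$ matrix $E$ is uniquely $E_1+iE_2$ with $E_1,E_2\in\mathbb H$, and we write $\Im E=E_2$. The following lemma is proved in Appendix \ref{app}.

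\begin{lemma}\label{l:PC}
Let $|a_0|^2+\vs|b_0|^2=1$ with $a_0\ne0$, and let $\nu=-\frac1\pi\log|a_0|$. Define $c$ by
\[
|c|^2=\vs\nu,\qquad\arg c=\arg(a_0b_0)-\frac\pi4-\arg\Gamma(1+i\nu).
\]
There is an entire matrix function $\NPC(\zeta)$, bounded with bounded inverse in $\Imag\zeta\ge0$, such that for real $\zeta$
\[
\NPC=\Psi_0\mat{a_0}0{\vs\bar b_0}1e^{i\zeta^2\sigma_3/4},\qquad\Psi_0(\zeta)\in\mathbb H .
\]
As $R\to+\infty$,
\[
\NPC(iR)=\diag\big(a_0(iR)^{-i\nu},(iR)^{i\nu}\big)+o(1),\qquad R\,\NPC_{12}(iR)/\NPC_{22}(iR)\to c .
\]
\end{lemma}

Define the local averages
\[
w_R(\xi,t)=R\int_0^\infty e^{-Rs}w\big(\xi-s/\sqrt{2t},t\big)\,ds .
\]

\begin{proposition}\label{p:model}
Let $\cT$ be admissible, and define $\nu$ by \eqref{nu}. Almost everywhere, $\nu/\gamma$ equals the density $\mu'$ of $\mu$, and the limit in \eqref{arg} exists. Define $\alpha$ by $|\alpha|^2=\mu'$ and \eqref{arg}, and put $\was=\alpha e^{i\nu\log2t}$. Then
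\[
\lim_{R\to\infty}\ \limsup_{t\to\infty,\ t\in\cT}\int_J\min(1,|w_R-\was|)\,d\xi=0 .
\]
\end{proposition}

\begin{proof}
Fix $\xi\in J$ at which Lemma \ref{l:reg} holds and the distribution function of $\mu$ has a finite derivative. Fix $\Lambda\ge1$. Call $t\in\cT$ \emph{regular} if the Hardy--Littlewood maximal functions of $w(\cdot,t)$ and of $t^\kappa|\bs(t,\cdot)-\bs_\infty|1_{\Omega\cap\R}$ are at most $\Lambda$ at $\xi$. For each $t\in\cT$, this fails on a set of $\xi$ of measure $O(1/\Lambda)$. So for almost every $\xi$, the regular times are unbounded once $\Lambda$ is large. By Fatou's lemma, it suffices to prove the pointwise assertions and
\begin{equation}\label{goal}
\lim_{R\to\infty}\limsup_{t\to\infty}|w_R(\xi,t)-\was(\xi,t)|=0
\end{equation}
along an unbounded set of regular times. Constants may now depend on $\xi$ and $\Lambda$.

\emph{Comparison.} Apply Lemma \ref{l:PC} with $a_0=a_\infty(\xi)$ and $b_0=b_\infty(\xi)$. Put $x=2t\xi$ and $\zeta=\sqrt{2t}(z-\xi)$, so that $\theta=t\xi^2-\zeta^2/2$. Define
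\[
N(z)=e^{-it\xi^2\sigma_3/2}\,m\,e^{it\xi^2\sigma_3/2},\qquad
E(z)=\Big(\frac{a_0}{a(z)}\Big)^{(1-\vs)/2}N(z)\NPC(\zeta)^{-1}.
\]
Then $E$ is analytic, and $|E|^2\lesssim h$ by Lemma \ref{l:h}. For real $z$,
\[
N(\NPC)^{-1}=\tilde\Psi^-\mat a0{\vs\bar b}1\mat{a_0}0{\vs\bar b_0}1^{-1}\Psi_0^{-1}.
\]
Put $g(z)=|\bs(t,z)-\bs_\infty(\xi)|\le2$. On the real axis, $|\Im E|\lesssim h^{1/2}g$. Indeed, where $g$ is small this follows from the last display and \eqref{Psih}, and elsewhere it follows from $|E|^2\lesssim h$.

Take a fixed half-disc in $\Omega$ centered at $\xi$. Let $H$ be the harmonic function on it with boundary values $g$ on the diameter and $1$ on the arc. Since $\Im E$ and $h$ are harmonic, the Cauchy--Schwarz inequality for harmonic measure gives $|\Im E|^2\lesssim hH$ in the half-disc.

Let $R_0$ be large, and let $y$ be small with $y\ge R_0/\sqrt{2t}$. Since $t$ is regular, \eqref{h2} and \eqref{holder} give
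\[
h(\xi+iy)\le2,\qquad H(\xi+iy)\lesssim y^{2\kappa}+t^{-\kappa}\lesssim y^{2\kappa}.
\]
By Harnack's inequality, $|\Im E|\lesssim y^\kappa$ on the disc $|z-\xi-iy|<y/2$. The Cauchy--Riemann equations then give $|E'(\xi+iy)|\lesssim y^{\kappa-1}$. Hence
\begin{equation}\label{liou}
|E(\xi+iy)-E(\xi+iy')|\lesssim y^\kappa,\qquad R_0/\sqrt{2t}\le y'\le y .
\end{equation}
The bounded analytic function $a^\vs-a_0^\vs$ is $O(g)$ on the real axis. So in the same range,
\begin{equation}\label{alim}
|a^\vs(\xi+iy)-a_0^\vs|\lesssim H(\xi+iy)\lesssim y^{2\kappa}.
\end{equation}

\emph{The outer limit.} Fix $y$ and let $t\to\infty$. By Lemmas \ref{l:delta} and \ref{l:PC}, $E(\xi+iy)(2t)^{-i\nu\sigma_3/2}$ tends to
\[
\Big(\frac{a_0}{\delta_+\delta_-}\Big)^{(1-\vs)/2}\diag\big(a_0^{-1}(iy)^{i\nu}\delta_+,\ (iy)^{-i\nu}\delta_-\big),\qquad\delta_\pm=\delta_\pm(\xi+iy).
\]
By \eqref{liou}, this matrix has a limit $\diag(e_+,e_-)$ as $y\downarrow0$. By \eqref{alim}, $\delta_+\delta_-\to a_0$. On the other hand, the definition of $\delta_\pm$ gives $|\delta_\pm|\to e^{-\pi\gamma(\xi)\mu'(\xi)/2}$. Therefore $\nu=\gamma\mu'$ and $|e_\pm|=1$.

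Since $\int|s-\xi-iy|^{-1}d\mu(s)=O(\log(1/y))$, we may replace $\gamma(\xi+iy)$ by $\gamma(\xi)$ in $\delta_\pm$. The expression under the limit in \eqref{arg} is continuous in $y$ and converges modulo $2\pi$ to $\arg(a_0e_+/e_-)$. So that limit exists, and
\[
\alpha(\xi)=\frac{c\,e_+}{k(\xi)\,e_-}.
\]

\emph{The inner limit.} Fix $R\ge R_0$ and let $z=\xi+iR/\sqrt{2t}$. By \eqref{liou} and \eqref{alim},
\begin{equation}\label{inner}
N(z)=\diag(e_+,e_-)\,(2t)^{i\nu\sigma_3/2}\NPC(iR)+o(1).
\end{equation}
In particular $|\psi_2(x)|=|N_{22}|\gtrsim1$ for large $R$ and $t$. Integrating the first equation of \eqref{psi} gives
\[
\frac{N_{12}}{N_{22}}=k\int_0^\infty e^{-Rs+is^2/2}\,w\big(\xi-s/\sqrt{2t},t\big)\,\frac{\psi_2(x-\sqrt{2t}\,s)}{\psi_2(x)}\,ds .
\]
Regularity of $t$ gives $\int_0^s|w(\xi-s'/\sqrt{2t},t)|\,ds'\lesssim s$. By Lemma \ref{l:h}, $|\psi_1|\lesssim1$ if $\vs=1$, and $|\psi_1|\le|\psi_2|$ if $\vs=-1$. In either case, the second equation of \eqref{psi} shows that the quotient in the integral is $1+O(se^{Cs})$. Hence, for large $R$,
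\[
w_R(\xi,t)=\frac Rk\,\frac{N_{12}}{N_{22}}+O(1/R).
\]
Now \eqref{inner} and Lemma \ref{l:PC} give \eqref{goal}.
\end{proof}

\section{Large-Time Asymptotics}\label{s:asy}

The number $\nu$ is a locally Lipschitz function of $\bs_\infty$ where $(\bs_\infty)_{22}\ne0$. So \eqref{besov} shows that $(\nu(\cdot-y)-\nu)\log t\to0$ in measure, uniformly for $|y|\le t^{-1/4}$. Since $\alpha\in L^2$, it follows that
\begin{equation}\label{slow}
\sup_{|y|\le t^{-1/4}}\|\was(\cdot-y,t)-\was(\cdot,t)\|_{L^2(J)}\to0 .
\end{equation}

\begin{lemma}\label{l:ws}
Let $\eta_t$ be a fixed probability density rescaled to a width at most $t^{-1/3}$. If $\eta_t*w-\was\to0$ in measure on $J$ along a sequence $t\to\infty$, then $w-\was\to0$ in measure on $J$ along that sequence.
\end{lemma}

\begin{proof}
Let $C\subset J$ be closed with $\mu_s(C)=0$. Then
\begin{multline*}
\int_C\int\eta_t(y)|w(\xi-y)-\was(\xi)|^2dy\,d\xi\\
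=\int_C\eta_t*|w|^2-2\Real\int_C(\eta_t*w)\overline{\was}+\int_C|\alpha|^2 .
\end{multline*}
The first term on the right has upper limit at most $\mu(C)=\int_C|\alpha|^2$. The second tends to $-2\int_C|\alpha|^2$, because $\eta_t*w$ is bounded in $L^2$ and $|\was|=|\alpha|$. So the left side tends to zero.

Since $|J\setminus C|$ can be made arbitrarily small, $w(\xi-y)-\was(\xi)\to0$ in measure with respect to $\eta_t(y)\,dy\,d\xi$. By \eqref{slow}, we may replace $\was(\xi)$ by $\was(\xi-y)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}]
Propositions \ref{p:adm2} and \ref{p:adm1} provide an admissible set $\cT$. Apply Proposition \ref{p:model} with $R=R(t)$ tending slowly to infinity, and then Lemma \ref{l:ws}. We obtain
\begin{equation}\label{meas}
w(\cdot,t)-\was(\cdot,t)\to0\quad\text{locally in measure}
\end{equation}
along $\cT$. In Theorem \ref{thm2}, this covers all large times.

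In Theorem \ref{thm1}, let $t=2T$ be any large time. By \eqref{gaps} there is $t_1\in\cT$ with $0\le t-t_1\le L=CT^{4/5}$. Let $\eta_t$ be a smooth probability density supported in $[-r,r]$, at scale $r=T^{-13/30}$. The equation $iw_t+w_{\xi\xi}/4t^2+f(\rho)w=0$ gives
\[
|\eta_t*(w(t)-w(t_1))(z)|\lesssim\frac1{T^2}\int_{t_1}^t|\eta_t''*w|(z)\,dt'+\frac1{rT^{1/2}}\int_{t_1}^t\int_{|\xi-z|\le r}|u|^3dx\,dt' .
\]
The first term has $L^2$ norm $O(LT^{-2}r^{-2})=O(T^{-1/3})$. By Lemma \ref{l:loc} with $p=3$, the second is $O(T^{3\epsilon_0-1/30})$ outside a set of measure $O(T^{-\epsilon_0})$.

Next, $w(t_1)-\was(t_1)\to0$ in $L^1_{\mathrm{loc}}$, by \eqref{meas} and the $L^2$ bound. So $\eta_t*w(t_1)-\was(t_1)\to0$ in measure, by \eqref{slow}. Also $\was(t)-\was(t_1)\to0$ in $L^2$, since $t/t_1\to1$. Lemma \ref{l:ws} now gives \eqref{meas} for all $t\to\infty$.

By \eqref{moment}, $\langle\xi\rangle w$ is bounded in $L^2$. Hence \eqref{meas} implies $\mathcal R\to0$ in $L^p(\R)$ for $1\le p<2$, and $we^{-i\nu\log2t}\to\alpha$ weakly in $L^2$. If $C$ is closed and $\mu_s(C)=0$, then $\limsup\int_C|w|^2\le\int_C|\alpha|^2$, so the convergence is strong in $L^2(C)$. This proves Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} follows from Lemma \ref{l:reg} and Proposition \ref{p:model}.
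\end{proof}

\appendix
\section{Formulae for Parabolic Cylinder Functions}\label{app}

We prove Lemma \ref{l:PC}. The construction is the classical one \cite{Its,DZ93}; compare \cite[Section 5]{LPS}. Put $\zeta_1=\zeta e^{-3\pi i/4}$, $\zeta_2=\zeta e^{-\pi i/4}$ and
\[
\Phi(\zeta)=\mat{e^{3\pi\nu/4}D_{-i\nu}(\zeta_1)}{c\,e^{\pi(i-\nu)/4}D_{i\nu-1}(\zeta_2)}{\vs\bar c\,e^{\pi(3\nu-i)/4}D_{-i\nu-1}(\zeta_1)}{e^{-\pi\nu/4}D_{i\nu}(\zeta_2)}.
\]
The recurrences $D_\lambda'+\frac z2D_\lambda=\lambda D_{\lambda-1}$ and $D_\lambda'-\frac z2D_\lambda=-D_{\lambda+1}$ show that
\begin{equation}\label{Phi}
\Phi'=-\big(\tfrac{i\zeta}2\sigma_3+U[c]\big)\Phi .
\end{equation}
Define $\NPC=\Phi\,e^{i\zeta^2\sigma_3/4}\diag(a_0,1)$.

By \cite[\S12.9]{DLMF}, $D_\lambda(z)\sim z^\lambda e^{-z^2/4}$ for $|\arg z|\le\pi/2$, while for $\pi/2\le\pm\arg z\le\pi$,
\[
D_\lambda(z)\sim z^\lambda e^{-z^2/4}-\frac{\sqrt{2\pi}}{\Gamma(-\lambda)}e^{\pm i\pi\lambda}z^{-\lambda-1}e^{z^2/4}.
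\]
Each term carries a factor $1+O(z^{-2})$. It follows that $\NPC$ is bounded in $\Imag\zeta\ge0$ and has the stated behavior at $\zeta=iR$. Its determinant is constant by \eqref{Phi}, hence equal to $a_0$. So the inverse is bounded too.

As $\zeta\to+\infty$ on the real axis, the same formulas give
\[
\Psi_0:=\Phi\mat10{-\tau}1=\zeta^{-i\nu\sigma_3}e^{-i\zeta^2\sigma_3/4}+o(1),\qquad
\tau=\vs\bar c\,\frac{\sqrt{2\pi}\,e^{\pi\nu/2-i\pi/4}}{\Gamma(1+i\nu)}.
\]
For real $\zeta$ the coefficient in \eqref{Phi} lies in $\mathbb H$, so $\Im\Psi_0$ is a solution that tends to zero. Since $\Phi^{-1}$ is bounded on $\R$, this solution vanishes, and $\Psi_0\in\mathbb H$.

Finally, $|\Gamma(1+i\nu)|^2=\pi\nu/\sinh\pi\nu$ gives $|\tau|^2=\vs(e^{2\pi\nu}-1)=|b_0/a_0|^2$. The choice of $\arg c$ then gives $\tau a_0=\vs\bar b_0$, which is the required factorization. \qed

\begin{thebibliography}{99}

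\bibitem{BP} Bahouri, H., Perelman, G. Global well-posedness for the derivative nonlinear Schr\"odinger equation. \emph{Invent. Math.} \textbf{229} (2022), 639--688.

\bibitem{BJM} Borghese, M., Jenkins, R., McLaughlin, K. T.-R. Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. \emph{Ann. Inst. H. Poincar\'e C} \textbf{35} (2018), 887--920.

\bibitem{DZ93} Deift, P., Zhou, X. A steepest descent method for oscillatory Riemann--Hilbert problems. \emph{Ann. of Math.} \textbf{137} (1993), 295--368.

\bibitem{DZ02} Deift, P., Zhou, X. Perturbation theory for infinite-dimensional integrable systems on the line. A case study. \emph{Acta Math.} \textbf{188} (2002), 163--262.

\bibitem{DZ03} Deift, P., Zhou, X. Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. \emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 1029--1077.

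\bibitem{BU} \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$.} Preprint, arXiv:2612.14554.

\bibitem{Graf} Graf, G. M. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} \textbf{132} (1990), 73--101.

\bibitem{HKNV} Harrop-Griffiths, B., Killip, R., Ntekoume, M., Vi\c{s}an, M. Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$. arXiv:2204.12548.

\bibitem{HN} Hayashi, N., Naumkin, P. Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations. \emph{Amer. J. Math.} \textbf{120} (1998), 369--389.

\bibitem{HNU} Hayashi, N., Naumkin, P., Uchida, H. Large time behavior of solutions for derivative cubic nonlinear Schr\"odinger equations. \emph{Publ. Res. Inst. Math. Sci.} \textbf{35} (1999), 501--513.

\bibitem{IT} Ifrim, M., Tataru, D. Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension. \emph{Nonlinearity} \textbf{28} (2015), 2661--2675.

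\bibitem{Its} Its, A. R. Asymptotic behavior of the solutions to the nonlinear Schr\"odinger equation, and isomonodromic deformations of systems of linear differential equations. \emph{Dokl. Akad. Nauk SSSR} \textbf{261} (1981), 14--18.

\bibitem{JLPS} Jenkins, R., Liu, J., Perry, P., Sulem, C. Soliton resolution for the derivative nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} \textbf{363} (2018), 1003--1049.

\bibitem{JLPS2} Jenkins, R., Liu, J., Perry, P., Sulem, C. Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities. \emph{Anal. PDE} \textbf{13} (2020), 1539--1578.

\bibitem{Kam} Kamvissis, S. Long time behavior for the focusing nonlinear Schr\"odinger equation with real spectral singularities. \emph{Comm. Math. Phys.} \textbf{180} (1996), 325--341.

\bibitem{KN} Kaup, D. J., Newell, A. C. An exact solution for a derivative nonlinear Schr\"odinger equation. \emph{J. Math. Phys.} \textbf{19} (1978), 798--801.

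\bibitem{KM} Kawamoto, M., Mizutani, H. Large-data modified wave operators for the defocusing nonlinear Schr\"odinger equation in one space dimension with subcritical long-range nonlinearity. Preprint, arXiv:2609.12518.

\bibitem{KV} Kitaev, A. V., Vartanian, A. H. Leading-order temporal asymptotics of the modified nonlinear Schr\"odinger equation: solitonless sector. \emph{Inverse Problems} \textbf{13} (1997), 1311--1339.

\bibitem{LPS} Liu, J., Perry, P., Sulem, C. Long-time behavior of solutions to the derivative nonlinear Schr\"odinger equation for soliton-free initial data. \emph{Ann. Inst. H. Poincar\'e C} \textbf{35} (2018), 217--265.

\bibitem{Lyons} Lyons, T. Differential equations driven by rough signals (I): an extension of an inequality of L. C. Young. \emph{Math. Res. Lett.} \textbf{1} (1994), 451--464.

\bibitem{NS} Natile, L., Savar\'e, G. A Wasserstein approach to the one-dimensional sticky particle system. \emph{SIAM J. Math. Anal.} \textbf{41} (2009), 1340--1365.

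\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 12.

\bibitem{OSTTW} Oberlin, R., Seeger, A., Tao, T., Thiele, C., Wright, J. A variation norm Carleson theorem. \emph{J. Eur. Math. Soc.} \textbf{14} (2012), 421--464.

\bibitem{Tao} Tao, T. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.} \textbf{4} (2007), 1--53.

\bibitem{TT} Tao, T., Thiele, C. \emph{Nonlinear Fourier analysis.} arXiv:1201.5129.

\bibitem{WKI} Wadati, M., Konno, K., Ichikawa, Y. H. A generalization of inverse scattering method. \emph{J. Phys. Soc. Japan} \textbf{46} (1979), 1965--1966.

\bibitem{ZM} Zakharov, V. E., Manakov, S. V. Asymptotic behavior of nonlinear wave systems integrated by the inverse scattering method. \emph{Soviet Physics JETP} \textbf{44} (1976), 106--112.

\bibitem{Zhou} Zhou, X. Direct and inverse scattering transforms with arbitrary spectral singularities. \emph{Comm. Pure Appl. Math.} \textbf{42} (1989), 895--938.

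\end{thebibliography}
\end{document}
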